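\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{tools}{Fundamental Tools}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The triangle condition on graphs of exponential growth]
{The triangle condition and mean-field critical behaviour for percolation
on quasi-transitive graphs of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Bernoulli bond percolation on an arbitrary quasi-transitive graph of
exponential volume growth. We prove that the critical two-point function belongs to
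$\ell^q$ for every $q>1$. In particular the triangle condition of Aizenman \& Newman
holds, and the critical exponents take their mean-field values $\beta=\gamma=1$,
$\delta=2$, with bounds which match up to constants. We assume neither
non-amenability nor the presence of a small parameter, so the result applies to all
Cayley graphs of lamplighter groups and of solvable groups which are not virtually
nilpotent. The proof rests on a four-point inequality, valid on every graph, which
reverses the BK inequality when a cross-ratio of two-point functions is small.
\end{abstract}
\maketitle

\section{Introduction}

Percolation on a quasi-transitive graph has a sharp phase transition: the expected
cluster size diverges at the same parameter $p_c$ above which infinite clusters
exist. This theorem goes back to Menshikov \cite{Men} and Aizenman \& Barsky
\cite{AB}, and Antunovi\'c \& Veseli\'c \cite{AV} proved it for all quasi-transitive
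graphs. Among the examples which motivated \cite{AV} were the lamplighter graphs,
which are amenable although they grow exponentially.

The differential inequalities behind sharpness also say something about the nature of
the transition. They show that the exponents of the percolation probability, the
expected cluster size and the critical cluster size distribution satisfy $\beta\le1$,
$\gamma\ge1$ and $\delta\ge2$. Equality holds on regular trees. It is expected to
hold on every quasi-transitive graph whose volume grows at least as fast as that of
$\ZZ^7$. A sufficient criterion is the \emph{triangle condition}, introduced by
Aizenman \& Newman \cite{AN}, see also Barsky \& Aizenman \cite{BA}.

The triangle condition has been verified by two kinds of arguments. The first kind is
perturbative. The lace expansion of Hara \& Slade \cite{HS} covers sufficiently
spread-out models on $\ZZ^d$, $d>6$, and the nearest neighbour model for $d\ge11$
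\cite{FH}. The second kind uses non-amenability. Schonmann \cite{Sch} treated highly
non-amenable graphs, Kozma \cite{Koz} products of two trees, and Hutchcroft
non-amenable hyperbolic graphs \cite{Hhyp} and non-unimodular graphs \cite{Hnon}.
A recent preprint of OpenAI \cite{OA1} announces that the critical two-point function
is a bounded operator on $\ell^2$ for every non-amenable quasi-transitive graph, which
implies the triangle condition. On an amenable graph this operator is never bounded.

Much less is known for amenable graphs of exponential growth. Hutchcroft showed that
critical clusters are finite \cite{Hexp}, a statement now announced for all
quasi-transitive graphs with $p_c<1$ \cite{OA2}. In the transitive case he also
bounded the tail of their size by a small negative power \cite{Hloc}. To our
knowledge, there was no amenable group all of whose Cayley graphs were known to
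satisfy the triangle condition.

We prove that exponential growth alone implies the triangle condition. Hence the
bounds on the critical exponents in \cite{AV} are attained on all quasi-transitive
graphs of exponential growth, lamplighter graphs included.

\medskip

The main difficulty is to show that large clusters spread out in the graph. Write
$\tau$ for the two-point function and $\chi$ for the expected cluster size. A priori,
almost all the mass of $\tau(x,\cdot)$ could lie on a set whose size is polynomial in
$\chi$. On an amenable graph such a set may have a very small boundary, so there is no
spectral gap to appeal to. We exclude this scenario in three steps.

First we show that two connections $x\lr a$ and $y\lr b$ are likely to occur in
different clusters if the exchanged connections $x\lr b$ and $y\lr a$ are much less
probable. Next we join such pairs of connections by open paths of length of order
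$\log\chi$. These paths are rare, but their probability cancels against the number of
times each configuration is counted. A packing argument, based on exponential growth,
then shows that \emph{some} of the mass of $\tau$ is spread over superpolynomially many
vertices. Finally, a sprinkling argument shows that \emph{almost all} of it is.

Several ingredients have predecessors. The first step uses the three-point inequality
of Gladkov \cite{Gla} and, like his proof, depth-first search. It plays the part which
the switching lemma plays for the Ising model. The counting of inserted paths is in
the spirit of Kesten's pattern theorem \cite{Kes}, and the packing argument resembles
the proof of Ruzsa's triangle inequality \cite{TV}. Surgery along paths of logarithmic
length was combined with exponential growth in \cite{Hloc}. The passage from the
triangle diagram to the exponents follows \cite{AN,New,Hder}. We use nothing from
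\cite{OA1,OA2}, and have not compared our method with theirs.

\medskip

The paper is organized as follows. Section \ref{s-results} contains the statements and
Section \ref{s-basics} the standard tools. The three steps above are carried out in
Sections \ref{s-four}, \ref{s-spread} and \ref{s-small}. We finish the proof of the
triangle condition in Section \ref{s-completion} and derive the critical exponents in
the last section.

\section{Notation and results}\label{s-results}

Let $G=(V,E)$ be an infinite, connected, locally finite graph, with graph distance $d$
and balls $B(x,n)$. We assume that $G$ is \emph{quasi-transitive}, i.e.\ that $Aut(G)$
has finitely many orbits on $V$. We fix a set $\mathcal F$ containing one vertex of
each orbit, and denote the maximal degree by $D$. The graph has \emph{exponential
growth} if there is a $g>0$ such that
\begin{equation}\label{e-growth}
|B(x,n)|\ge e^{gn}\qquad\text{for all }x\in V,\ n\ge0.
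\end{equation}

Under $\PP=\PP_p$ the edges are open with probability $p$, independently. We write
$x\lr y$ if $x$ and $y$ are joined by an open path, and $C_x$ for the vertex set of
the cluster of $x$. For a subgraph $H$, the symbols $x\lr_H y$ and $C_x^H$ refer to
open paths in $H$. The event $x\lr_Hy$ is empty unless both vertices lie in $H$.
Deleting a vertex set $W$ gives the subgraph $G\setminus W$. We put
\[
\tau_p(x,y):=\PP_p(x\lr y),\qquad \chi_x(p):=\EE_p|C_x|,\qquad
\chi(p):=\max_{x}\chi_x(p),
\]
and omit $p$ when no confusion is possible. The percolation threshold is $p_c$. The
\emph{triangle diagram} is
\[
\nabla_p(x,y):=\sum_{z,w\in V}\tau_p(x,z)\tau_p(z,w)\tau_p(w,y),
\]
and the \emph{triangle condition} says that $\nabla_{p_c}(x,x)<\infty$ for all $x$.

\begin{theorem}\label{t-main}
Let $G$ be a quasi-transitive graph of exponential growth. Then
\[
\sum_{y\in V}\tau_{p_c}(x,y)^q<\infty\qquad\text{for all }x\in V\text{ and all }q>1.
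\]
In particular, the triangle condition holds.
\end{theorem}

The range of $q$ is optimal, since $\chi(p_c)=\infty$. In the next statement $\asymp$
means that the ratio of the two sides lies between positive constants depending only
on $G$.

\begin{theorem}\label{t-exponents}
Let $G$ be a quasi-transitive graph of exponential growth. For every vertex $x$,
\begin{align*}
\EE_p|C_x|&\asymp(p_c-p)^{-1} &&\text{as }p\uparrow p_c,\\
\PP_{p_c}(|C_x|\ge n)&\asymp n^{-1/2} &&\text{as }n\to\infty,\\
\PP_p(|C_x|=\infty)&\asymp p-p_c &&\text{as }p\downarrow p_c.
\end{align*}
Thus $\gamma=1$, $\delta=2$ and $\beta=1$.
\end{theorem}

By the theorems of Milnor, Wolf and Tits, both results apply to every Cayley graph of
a finitely generated solvable or linear group which is not virtually nilpotent.

\begin{remark}\label{r-unimodular}
If $Aut(G)$ is not unimodular, both theorems are due to Hutchcroft. The exponents are
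computed in \cite{Hnon}, and $\tau_{p_c}$ is a bounded operator on $\ell^q$ for
$1<q<\infty$ by \cite{Hnon,HL2}. In the proofs we therefore assume that $Aut(G)$ is
unimodular. This is automatic for amenable quasi-transitive graphs, see
\cite[Chapter 8]{LP}.
\end{remark}

To state the inequality on which the proofs rest, we abbreviate
\[
\{xa|yb\}:=\{x\lr a,\ y\lr b,\ x\nlr y\}.
\]
The BK inequality gives $\PP(xa|yb)\le\tau(x,a)\tau(y,b)$. The following converse
needs no assumption on symmetry or growth.

\begin{proposition}\label{p-four}
Consider bond percolation with parameter $p\in\,]0,1[$ on a locally finite graph. Let
$x,a,y,b$ be vertices with $\tau(x,a)\tau(y,b)>0$, and put
\[
\kappa:=\frac{\tau(x,b)\,\tau(y,a)}{\tau(x,a)\,\tau(y,b)}.
\]
Then
\[
\PP(xa|yb)\ge\tau(x,a)\,\tau(y,b)
\Big(1-\frac9p\,\kappa^{1/3}\log_2\frac{2}{\tau(y,b)}\Big).
\]
\end{proposition}

\section{Basic facts}\label{s-basics}

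We use the FKG and BK inequalities and the Russo formula freely, see \cite{Gri}. We
also need the following known results.

\begin{tools}
\begin{itemize}
\item[\upshape a)] \textbf{Sharpness} {\upshape\cite{AV}}. For $p<p_c$ the cluster
size has an exponential tail, and $\chi(p)\to\infty$ as $p\uparrow p_c$. If $p_c<1$,
there is a $c>0$ such that, for small $h>0$ and small $p-p_c>0$,
\begin{equation}\label{e-AV}
\sum_{x\in\mathcal F}\EE_{p_c}\big(1-e^{-h|C_x|}\big)\ge c\sqrt h,\qquad
\sum_{x\in\mathcal F}\PP_p(|C_x|=\infty)\ge c(p-p_c).
\end{equation}
\item[\upshape b)] \textbf{Tree graph bounds} {\upshape\cite{AN}}. We have
$\PP(a,w\in C_x)\le\sum_z\tau(x,z)\tau(z,a)\tau(z,w)$, as well as
$\EE|C_x|^2\le\chi^3$ and $\EE|C_x|^5\le105\chi^9$.
\item[\upshape c)] \textbf{Mass transport} {\upshape\cite[Chapter 8]{LP}}. If $Aut(G)$
is unimodular, there is a $K_0\ge1$ such that every $f\colon V^2\to[0,\infty]$ which
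is invariant under the diagonal action of $Aut(G)$ satisfies
\begin{equation}\label{e-MT}
\max_x\sum_yf(x,y)\le K_0\max_y\sum_xf(x,y).
\end{equation}
\item[\upshape d)] \textbf{Exploration bound} {\upshape\cite{OS}}. Suppose that an
event $A$ is determined by revealing, adaptively, a random number $N$ of edges from a
fixed finite set. Then
\begin{equation}\label{e-OS}
\Big|\frac{d}{dp}\PP_p(A)\Big|\le\Big(\frac{\PP_p(A)\,\EE_pN}{p(1-p)}\Big)^{1/2}.
\end{equation}
\end{itemize}
\end{tools}

The last bound is the Cauchy--Schwarz inequality. Indeed, the derivative equals
$\EE_p(\one_A\Sigma)/(p(1-p))$, where $\Sigma$ is the sum of $\omega_e-p$ over the
revealed edges, and $\EE_p\Sigma^2=p(1-p)\EE_pN$.

Since $\chi(p)\ge p^n|B(x,n)|$, sharpness and \eqref{e-growth} give
$p_c\le e^{-g}<1$. Also $p_c\ge1/D$. For $p<p_c$ the exponential tail makes $\chi_x$
differentiable, and the Russo formula and the BK inequality give
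\begin{equation}\label{e-Russo}
\chi_x'(p)=\sum_{y\in V}\sum_{e\in E}\PP_p(e\text{ is pivotal for }x\lr y)
\le D\chi(p)^2.
\end{equation}
Consequently, for $p_0<p<p_c$,
\begin{equation}\label{e-Lip}
\frac1{\chi(p_0)}-\frac1{\chi(p)}\le D(p-p_0)
\qquad\text{and}\qquad \chi(p)\ge\frac1{D(p_c-p)}.
\end{equation}

We measure how far the two-point function is spread out by
\[
m_x(t):=\sum_{a:\ \tau(x,a)\le t}\tau(x,a),\qquad m(t):=\max_xm_x(t).
\]
Every vertex lies within a bounded distance of every orbit, and
$\tau(x,a)\ge p^{d(x,x')}\tau(x',a)$ by the FKG inequality. Hence there is a
$c_0\in\,]0,1]$ such that, for all $p\in[p_c/2,p_c[$, $x\in V$ and $t>0$,
\begin{equation}\label{e-compare}
\chi_x\ge c_0\chi,\qquad m_x(t/c_0)\ge c_0\,m(t).
\end{equation}
The letters $c$ and $K$ will denote positive constants which depend only on $G$ and
may change from line to line.

\medskip

We next recall \emph{depth-first search} from a vertex $y$ of a finite graph with
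ordered edges. At time $t$ there is a set $V_t$ of visited vertices and an open path
in $V_t$ starting at $y$, called the \emph{stack}. Initially both consist of $y$
alone. If the last vertex of the stack has an unrevealed edge to an unvisited vertex,
we reveal the first such edge. If that edge is open, its other endpoint is visited and
appended to the stack. If there is no such edge to reveal, we remove the last vertex
from the stack. Thus all edges from a removed vertex to unvisited vertices are closed.

Let $\cG_t$ be the $\sigma$-algebra generated by the first $t$ steps. Given $\cG_t$,
the unrevealed edges have their original product law. They include all edges with no
endpoint in $V_t$.

The following inequality is due to Gladkov \cite{Gla}. We reproduce his argument for
completeness.

\begin{lemma}\label{l-Gladkov}
For independent bond percolation on a finite graph, with arbitrary edge probabilities
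in $[0,1]$,
\[
\PP(x\lr y,\ x\lr z)^2\le8\,\tau(x,y)\tau(x,z)\tau(y,z).
\]
\end{lemma}

\begin{proof}
We may assume that the vertices are distinct. Run depth-first search from $x$ until
$y$ or $z$ is visited or the stack is empty. Complete the edges revealed by time $t$
to two configurations $\omega^1,\omega^2$, independently given $\cG_t$. Let $q_t$ be
the probability that there are an $\omega^1$-open path from $x$ to $z$ and an
$\omega^2$-open path from $y$ to $z$ which share no revealed edge.

We have $q_0=\tau(x,z)\tau(y,z)$, and we claim that $q_{t+1}\le q_t$. Condition on
$\cG_t$ and on both configurations off the next edge $e$. If suitable paths exist
without $e$, both events occur. Otherwise the event at time $t+1$ can occur only if
$e$ is open and there are suitable paths of which exactly one, say the $i$-th, uses
$e$. In that case the event at time $t$ occurs whenever $e$ is open in $\omega^i$.
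This proves the claim.

Let $A$ be the event that the search stops at $y$, and let $\xi$ be the conditional
probability of $x\lr z$ when it stops. On $A$ the stack is a path from $x$ to $y$, and
$x\lr z$ means that $z$ is joined to the stack by unrevealed edges. Suppose that this
happens in both completions. Comparing the two points where the stack is reached, we
obtain paths as above, possibly after exchanging $\omega^1$ and $\omega^2$. Hence
$\EE(\xi^2;A)\le2q_0$, and
\[
\PP(A,\ x\lr z)^2\le\PP(A)\,\EE(\xi^2;A)\le2\tau(x,y)\tau(x,z)\tau(y,z).
\]
The same bound holds with $y$ and $z$ exchanged, and the lemma follows.
\end{proof}

\section{The four-point inequality}\label{s-four}

We explore the cluster of $y$ and keep track of the extent to which it obstructs the
connection from $x$ to $a$. The exploration is cut into stages, in each of which the
conditional probability of reaching $b$ doubles. The loss in one stage is charged to
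the part of the stack created during that stage.

\begin{proof}[Proof of Proposition \ref{p-four}]
By exhaustion we may assume that the graph is finite. We may also assume that
$\kappa\le1$. Put $u:=\tau(x,a)$ and $v:=\tau(y,b)$. Run depth-first search from $y$
until the time $T$ at which $b$ is visited or the stack is empty. Consider the
martingales
\[
M_t:=\PP(y\lr b\mid\cG_t),\qquad A_t:=\PP(y\lr a\mid\cG_t),\qquad
Y_t:=\PP(x\lr a,\ x\nlr y\mid\cG_t).
\]
On the event defining $Y_t$ the cluster of $x$ avoids $V_t$, so $Y_t\le u$. Since
$M_T$ is the indicator of $y\lr b$, we have $\EE(M_TY_T)=\PP(xa|yb)$. The FKG
inequality gives $\tau(x,y)\le\tau(x,b)/v$, so by Lemma \ref{l-Gladkov}
\begin{equation}\label{e-start}
M_0Y_0=v\big(u-\PP(x\lr a,\ x\lr y)\big)\ge uv\big(1-\sqrt{8\kappa}\big).
\end{equation}

\emph{Stages.} Let $J\le\log_2(2/v)$ be the least integer with $2^Jv>1$. Let
$\sigma_j$ be the first time at which $M_t\ge2^jv$, or $T$ if there is no such time.
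Then $\sigma_0=0$ and $\sigma_J=T$. Fix $0\le j<J$. The event
$E_j:=\{\sigma_j<\sigma_{j+1}\}$ belongs to $\cG_{\sigma_j}$ and implies
$M_{\sigma_j}\ge2^jv$. Hence $\PP(E_j)\le2^{-j}$.

Let $H$ be the graph with the vertices of $V_{\sigma_j}$ deleted. For $t\ge\sigma_j$
define the martingales
\[
U_t:=\PP(x\lr_Ha\mid\cG_t),\qquad R_t:=\PP(x\lr_Hb\mid\cG_t).
\]
They satisfy $U_{\sigma_j}\le u$ and $R_{\sigma_j}\le\tau(x,b)$. For $t\ge\sigma_j$
the stack consists of a path in $V_{\sigma_j}$ followed by a path in $H$. If the
second path is empty, put $\Phi_t:=0$. Otherwise let $w$ be its first vertex, and put
\[
\Phi_t:=\PP(w\lr_Hb\mid\cG_t)\;\PP(x\lr_Ha,\ x\lr_Hw\mid\cG_t).
\]
Under the conditional law, which is a product measure, Lemma \ref{l-Gladkov} gives
\[
\Phi_t^2\le8\,U_t\,\PP(x\lr_Hw\mid\cG_t)\,\PP(a\lr_Hw\mid\cG_t)\,
\PP(w\lr_Hb\mid\cG_t)^2.
\]
By the FKG inequality, $\PP(x\lr_Hw\mid\cG_t)\PP(w\lr_Hb\mid\cG_t)\le R_t$. As $w$ is
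known to be connected to $y$, the two remaining probabilities are at most $A_t$ and
$M_t$. Therefore
\begin{equation}\label{e-Phi}
\Phi_t^2\le8\,U_tR_tA_tM_t.
\end{equation}

\emph{A submartingale.} We claim that $M_tY_t+\Phi_t$ is a submartingale for
$t\ge\sigma_j$.

A step which removes a vertex from the stack reveals nothing, so it can change this
quantity only if the vertex is $w$. At that moment all edges from
$V_t\setminus V_{\sigma_j}$ to unvisited vertices are closed, and $b$ is unvisited.
So $\Phi$ is zero both before and after the step.

Now consider a step which reveals an edge $e$ from the last vertex of the stack to an
unvisited vertex $z$. Let $d_1$ and $d_2$ be the conditional probabilities, given
$\cG_t$ and given that $e$ is closed, of the events
\[
\{z\lr b,\ z\nlr y\}\qquad\text{and}\qquad\{x\lr a,\ x\lr z,\ z\nlr y\}.
\]
If $e$ is open rather than closed, then $M_{t+1}$ is larger by $d_1$ and $Y_{t+1}$ is
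smaller by $d_2$. Hence
\[
\EE(M_{t+1}Y_{t+1}-M_tY_t\mid\cG_t)=-p(1-p)d_1d_2.
\]
On both events the cluster of $z$ avoids $V_t$, and in particular lies in $H$. Suppose
first that the stack meets $H$. Then the two events make $e$ pivotal for the first,
respectively the second, increasing event in the definition of $\Phi_t$. So
$\EE(\Phi_{t+1}-\Phi_t\mid\cG_t)\ge p(1-p)d_1d_2$. If the stack does not meet $H$,
then $\Phi_t=0$. With probability $p$ the edge is open, in which case $w=z$ and
$\Phi_{t+1}\ge d_1d_2$. The claim follows in both cases.

\emph{The loss in one stage.} Let $N\ge1$. Let $\rho$ be the first time
$t\ge\sigma_j$ at which $U_t>Nu$ or $t=\sigma_{j+1}$. In one step the conditional
probability of an increasing event grows at most by a factor $1/p$. So on $E_j$ we
have $U_\rho\le Nu/p$ and $M_\rho\le2^{j+1}v/p$. Since $\Phi_{\sigma_j}=0$, optional
stopping, \eqref{e-Phi} and the Cauchy--Schwarz inequality give
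\begin{align*}
\EE(M_{\sigma_j}Y_{\sigma_j}-M_\rho Y_\rho)\le\EE(\Phi_\rho;E_j)
&\le\frac4p\Big(2^jNuv\;\EE(R_\rho;E_j)\;\EE A_\rho\Big)^{1/2}\\
&\le\frac4p\big(Nuv\,\tau(x,b)\tau(y,a)\big)^{1/2}=\frac4p\,uv\sqrt{N\kappa}.
\end{align*}
By the maximal inequality for $U$, the event $\{\rho<\sigma_{j+1}\}$ has probability
at most $2^{-j}/N$. On this event $M_\rho Y_\rho\le2^{j+1}uv$. Thus
\[
\EE(M_\rho Y_\rho-M_{\sigma_{j+1}}Y_{\sigma_{j+1}})\le2uv/N.
\]
Summing over $j$ and using \eqref{e-start}, we arrive at
\[
1-\frac{\PP(xa|yb)}{uv}\le\sqrt{8\kappa}+J\Big(\frac4p\sqrt{N\kappa}+\frac2N\Big).
\]
It remains to take $N=\kappa^{-1/3}$, or to let $N\to\infty$ if $\kappa=0$.
\end{proof}

\section{Spreading of the two-point function}\label{s-spread}

From now on $G$ is quasi-transitive and of exponential growth, and $Aut(G)$ is
unimodular. In this section $p\in[p_c/2,p_c[$, and we write
\[
L:=\log\chi,\qquad\lambda:=\log(2/p_c),\qquad r:=\lfloor L/\lambda\rfloor.
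\]
We take $p$ so close to $p_c$ that $L\ge1$ and $r\ge L/(2\lambda)$. Note that
$p^r\chi\ge1$. The aim is to prove the following.

\begin{proposition}\label{p-spread}
Let $A>0$. If $p<p_c$ is close enough to $p_c$, then $m_x(\chi^{-A})\ge1$ for all
$x\in V$.
\end{proposition}

We begin by joining two different clusters along a geodesic from $x$ to $y$. Opening
the geodesic costs a factor $p^{d(x,y)}$, which may be as small as a negative power of
$\chi$. The point of the next lemma is that this factor does not appear in the bound.

\begin{lemma}\label{l-corridor}
If $1\le d(x,y)\le r$, then for every $t>0$
\[
\sum_{a,b:\ \tau(a,b)\le t}\PP(xa|yb)\le KL^3\chi\,\big(m(t)+1\big).
\]
\end{lemma}

\begin{proof}
Let $n:=d(x,y)$ and let $\pi_0$ be a geodesic from $x$ to $y$. The images of this
directed path under $Aut(G)$ will be called \emph{corridors}. Give each corridor the
weight $\nu$, where $1/\nu$ is the number of corridors starting at $x$. Apply
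\eqref{e-MT}, with $f(z,z')$ the total weight of the corridors which contain $z$ and
start at $z'$. It shows that the corridors through a given vertex have total weight at
most $K_0(n+1)$. So those which meet a given corridor have total weight at most
$\mu:=K_0(n+1)^2$.

Call a corridor \emph{essential} for $(a,b)$ if it is open, $a\lr b$, and every open
path from $a$ to $b$ uses one of its edges. If $xa|yb$ occurs and we open $\pi_0$,
then $\pi_0$ becomes essential. Hence
\begin{equation}\label{e-insert}
\PP(\pi_0\text{ is essential for }(a,b))\ge p^n\,\PP(xa|yb).
\end{equation}

Let $Z_{ab}$ be the total weight of the corridors which are essential for $(a,b)$, and
let $k:=\lceil L\rceil$. If $Z_{ab}\ge2k\mu$, then choosing corridors one after
another shows that there are at least $(Z_{ab}/2\nu)^k/k!$ sets of $k$ pairwise
vertex-disjoint essential corridors.

Given such a set, contract each of its members in the open subgraph, and take a
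self-avoiding path from $a$ to $b$ in the resulting graph. This path visits all $k$
contracted corridors, since they are essential. So there are an ordering
$\pi_1,\dots,\pi_k$ and vertices $u_i,v_i\in\pi_i$ such that the events
\[
a\lr u_1,\quad\pi_1\text{ is open},\quad v_1\lr u_2,\quad\dots,\quad
\pi_k\text{ is open},\quad v_k\lr b
\]
occur disjointly. Given $v_{i-1}$, where $v_0=a$, the sum of
$\tau(v_{i-1},u_i)\,\nu p^n$ over $u_i$, $\pi_i$ and $v_i$ is at most $\mu p^n\chi$.
The BK inequality therefore gives
\[
\sum_b\EE\big((Z_{ab}/2)^k;\,Z_{ab}\ge2k\mu\big)\le k!\,\chi\,(\mu p^n\chi)^k.
\]
Put $\zeta:=2ek\mu p^n\chi$. Then $\zeta\ge2k\mu$, because $p^n\chi\ge1$. It follows
that
\[
\sum_b\EE(Z_{ab};\,Z_{ab}>\zeta)\le\zeta\chi\Big(\frac{2k\mu p^n\chi}{\zeta}\Big)^k
=\zeta\chi e^{-k}\le\zeta.
\]
Moreover $\EE(Z_{ab};Z_{ab}\le\zeta)\le\zeta\tau(a,b)$. Thus, for every $a$,
\begin{equation}\label{e-Z}
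\sum_{b:\ \tau(a,b)\le t}\EE Z_{ab}\le\zeta\big(m(t)+1\big).
\end{equation}
Finally, apply \eqref{e-MT} to
\[
f(z,a):=\nu\sum_{\pi\text{ starts at }z}\ \ \sum_{b:\ \tau(a,b)\le t}
\PP(\pi\text{ is essential for }(a,b)).
\]
By symmetry and \eqref{e-insert}, $\sum_af(x,a)$ is at least $p^n$ times the sum in
the lemma. On the other hand, $\sum_zf(z,a)$ is the left side of \eqref{e-Z}. Since
$K_0\zeta p^{-n}\le KL^3\chi$, the lemma follows.
\end{proof}

To prove Proposition \ref{p-spread} we walk away from a fixed vertex and carry along a
marker which is well connected to the current position. When its connection
probability drops sharply, we replace the marker by a new one. Such a drop makes the
cross-ratio in Proposition \ref{p-four} small. If $\tau$ were concentrated, Lemma
\ref{l-corridor} would then force the two markers to be well connected to each other.
This leaves too few sequences of markers to account for an exponentially large ball.

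\begin{proof}[Proof of Proposition \ref{p-spread}]
Put $\eta:=g/(4\lambda)$, so that $|B(x,jr)|\ge\chi^{2\eta j}$ for all integers
$j\ge0$. We show by induction that for every integer $i\ge0$ there is an
$\alpha_i\ge0$ with
\begin{equation}\label{e-induction}
m(\chi^{-i\eta})\ge\chi L^{-\alpha_i}\qquad\text{for all $p$ close enough to $p_c$.}
\end{equation}
Together with \eqref{e-compare}, this implies the proposition. For $i=0$ we have
$m(1)=\chi$.

Assume \eqref{e-induction} for some $i$. Fix an integer $j$ with
$\eta j\ge2+(i+1)\eta$, and set
\[
t:=\chi^{-i\eta},\qquad s:=t\chi^{-\eta},\qquad
\Lambda:=L^{\alpha_i+1},\qquad\Theta:=\Lambda^2L^8.
\]
Define $\alpha_{i+1}$ by $L^{\alpha_{i+1}}=\Lambda^2\Theta^jL^4$. This number does not
depend on $p$. Suppose that
\begin{equation}\label{e-contra}
m(s)<\chi L^{-\alpha_{i+1}}.
\end{equation}
We derive a contradiction when $L$ is large.

For $x\in V$ let $\varsigma_x$ be the probability measure on $V$ proportional to
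$\tau(x,a)\one\{s<\tau(x,a)\le t/c_0\}$. By \eqref{e-compare}, \eqref{e-induction} and
\eqref{e-contra}, the normalizing sum is at least $c_0\chi L^{-\alpha_i}/2$. Hence
\begin{equation}\label{e-sigma}
\varsigma_x(a)\le\frac{\Lambda\,\tau(x,a)}{\chi}\qquad\text{and}\qquad
\varsigma_x(a)\le\frac{\Lambda t}{\chi}.
\end{equation}

\emph{The markers.} Fix $o\in V$. For $y\in B(o,jr)$ choose vertices
$o=x_0,x_1,\dots,x_j=y$ with $d(x_{l-1},x_l)\le r$. Let $b_0,\dots,b_j$ be independent
random vertices, where $b_l$ has law $\varsigma_{x_l}$. Put $a_0:=b_0$. We call step
$l\ge1$ a \emph{renewal} if
\[
\tau(x_l,a_{l-1})<\Theta^{-1}\tau(x_{l-1},a_{l-1}).
\]
At a renewal put $a_l:=b_l$, and otherwise $a_l:=a_{l-1}$. By \eqref{e-sigma} and
induction on $l$,
\begin{equation}\label{e-marker}
\mathrm{Prob}(a_l=a)\le(2\Theta)^l\,\frac{\Lambda\,\tau(x_l,a)}{\chi}.
\end{equation}

Say that step $l$ \emph{fails} if it is a renewal and $\tau(a_{l-1},b_l)\le s$. We
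show that this is unlikely. We may assume that $x_l\ne x_{l-1}$, since otherwise there
is no renewal. By \eqref{e-sigma},
\[
\mathrm{Prob}\big(\tau(x_{l-1},b_l)>\Theta^{1/2}\tau(x_l,b_l)\big)
\le\frac{\Lambda}{\chi}\sum_b\Theta^{-1/2}\tau(x_{l-1},b)\le L^{-4}.
\]
Suppose that this event does not occur and that step $l$ is a renewal. Write
$a=a_{l-1}$ and $b=b_l$. The cross-ratio of $x_{l-1},a,x_l,b$ then satisfies
$\kappa\le\Theta^{-1/2}\le L^{-4}$, while
$\log_2(2/\tau(x_l,b))\le\log_2(2/s)=O(L)$. So for large $L$, Proposition
\ref{p-four} gives
\[
\tau(x_{l-1},a)\,\tau(x_l,b)\le2\,\PP(x_{l-1}a|x_lb).
\]
The vertices $a_{l-1}$ and $b_l$ are independent. By \eqref{e-sigma},
\eqref{e-marker} and Lemma \ref{l-corridor},
\begin{align*}
\mathrm{Prob}(\text{step $l$ fails})
&\le L^{-4}+\frac{2\Lambda^2(2\Theta)^j}{\chi^2}
\sum_{a,b:\ \tau(a,b)\le s}\PP(x_{l-1}a|x_lb)\\
&\le L^{-4}+K\Lambda^2(2\Theta)^jL^3\,\frac{m(s)+1}{\chi}.
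\end{align*}
By \eqref{e-contra} this tends to zero as $L\to\infty$, uniformly in $y$. So for large
$L$, with probability at least $1/2$ no step fails.

\emph{Counting.} Let $I\subset\{1,\dots,j\}$ be the set of renewals, let $k:=|I|$, and
let $z_0,\dots,z_k$ be the vertices $b_l$, $l\in\{0\}\cup I$, in order. If no step
fails, then
\begin{equation}\label{e-chain}
\tau(z_{n-1},z_n)>s\quad(1\le n\le k),\qquad\tau(z_k,y)\ge s\,\Theta^{-j}.
\end{equation}
Indeed, when the last marker is chosen its connection probability to the current
position exceeds $s$, and each later step reduces this at most by a factor $\Theta$.

By \eqref{e-sigma}, any given value of $(I,z_0,\dots,z_k)$ has probability at most
$\varsigma_o(z_0)(\Lambda t/\chi)^k$, whatever $y$ is. Subject to \eqref{e-chain},
there are at most $\chi/s$ choices of $z_n$ given $z_{n-1}$, and at most
$\chi\Theta^j/s$ choices of $y$ given $z_k$. Summing the probability that no step
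fails over $y\in B(o,jr)$, we obtain
\[
\frac12\chi^{2\eta j}\le\frac12|B(o,jr)|
\le2^j\Big(\frac{\Lambda t}{s}\Big)^j\frac{\chi\Theta^j}{s}
=(2\Lambda\Theta)^j\chi^{\eta j+1+(i+1)\eta}.
\]
By the choice of $j$, this gives $\chi\le2(2\Lambda\Theta)^j$. The right side is a
constant times a fixed power of $\log\chi$, so this is false for $p$ close to $p_c$.
Hence \eqref{e-contra} fails for all such $p$, which completes the induction.
\end{proof}

\section{The mass of small sets}\label{s-small}

We now show that a set of polynomial size carries very little of the mass of $\tau$.

\begin{proposition}\label{p-small}
Let $A>0$ and $0<\varepsilon\le1$. If $p<p_c$ is close enough to $p_c$, then
\[
\sum_{x\in S}\tau_p(o,x)\le\chi(p)^\varepsilon
\qquad\text{for all $o\in V$ and all $S\subset V$ with $|S|\le\chi(p)^A$.}
\]
\end{proposition}

We apply Proposition \ref{p-spread} at a smaller parameter $p_0$. It allows each
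vertex of $C_o\cap S$ to escape from $S$ at a small cost, and then to pick up about
$\chi$ new vertices on average. Since $\EE|C_o|\le\chi$, the set $C_o\cap S$ must be
small on average.

\begin{proof}
Unmarked quantities refer to the parameter $p$. Choose $p_0<p$ such that
$\chi_0:=\chi(p_0)$ equals $\chi^{\varepsilon/12}$. Then $p_0\to p_c$ as $p\to p_c$,
and $p-p_0\ge1/(2D\chi_0)$ by \eqref{e-Lip}. Couple the two percolation processes by
independent uniform edge labels. Let $W_x\subset C_x$ be the vertex set of the
$p_0$-cluster of $x$. Put $N:=|S|\ge1$ and $t:=N^{-2}\chi^{-6}$. As $t$ is bounded
below by a fixed negative power of $\chi_0$, Proposition \ref{p-spread} gives
\begin{equation}\label{e-jump}
\sum_{z:\ \tau_{p_0}(x,z)\le t}\tau_{p_0}(x,z)\ge1\qquad\text{for all }x\in V.
\end{equation}

\emph{Escape from $S$.} For every finite set $F$,
\begin{equation}\label{e-hit}
\sum_z\EE\big(|C_z|;\,C_z\cap F\ne\emptyset\big)\le\sum_{y\in F}\EE|C_y|^2
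\le|F|\chi^3.
\end{equation}
Hence the set
\[
S':=\big\{z:\ \EE(|C_z|;\,C_z\cap S\ne\emptyset)>1/N\big\}
\]
has at most $N^2\chi^3$ elements. For a finite set $W$ let $\partial W$ be the set of
vertices outside $W$ which have a neighbour in $W$, and put
\[
\psi(W):=\sum_{w\in\partial W\setminus S'}\EE|C_w^{G\setminus W}|\le D|W|\chi.
\]
If $z\in W$, every vertex of $C_z\setminus W$ belongs to $C_w^{G\setminus W}$ for some
$w\in\partial W\cap C_z$. So
\[
|W|+\psi(W)\ge\EE\big(|C_z|;\,C_z\cap S'=\emptyset\big)
\ge c_0\chi-\EE\big(|C_z|;\,C_z\cap S'\ne\emptyset\big).
\]
We use this deterministic inequality for $W=W_x$, sum over the $z\in W_x$ with
$\tau_{p_0}(x,z)\le t$, and take the expectation. By \eqref{e-jump}, and \eqref{e-hit}
with $F=S'$,
\[
\EE|W_x|^2+\EE\big(|W_x|\psi(W_x)\big)\ge c_0\chi-t|S'|\chi^3\ge c_0\chi-1.
\]
Since $\EE|W_x|^2\le\chi_0^3\le\chi^{1/4}$, the second term on the left is at least
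$c_0\chi/2$ for $p$ close to $p_c$. The Cauchy--Schwarz inequality and the tree graph
bound now give
\begin{equation}\label{e-psi}
\EE\frac{\psi(W_x)}{|W_x|^2}
\ge\frac{\big(\EE(|W_x|\psi(W_x))\big)^2}{\EE\big(|W_x|^4\psi(W_x)\big)}
\ge\frac{(c_0\chi/2)^2}{105D\chi\chi_0^9}=\frac{c\chi}{\chi_0^9}.
\end{equation}

\emph{Disjoint branches.} For a $p_0$-cluster $W$ which meets $S$, let
\[
\Gamma(W):=\big\{z\notin W:\ z\lr W,\ \ C_z^{G\setminus W}\cap S=\emptyset\big\}.
\]
These sets are pairwise disjoint. To see this, suppose that
$z\in\Gamma(W)\cap\Gamma(W')$ with $W\ne W'$. Follow an open path from $z$ until it
first meets $W\cup W'$, say in $W$. It can be continued inside $W$ to a vertex of $S$.
The whole path avoids $W'$, which contradicts $z\in\Gamma(W')$. It follows that
\begin{equation}\label{e-branches}
|C_o|\ge\sum_{x\in S}\one\{o\lr x\}\frac{|\Gamma(W_x)|}{|W_x|}.
\end{equation}

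Fix $x\in S$ and condition on $W_x=W$. The edges of $G\setminus W$ are then open with
probability $p$, and the edges between $W$ and $\partial W$ with probability
$\varrho:=(p-p_0)/(1-p_0)$, all independently. The conditional probability of $o\lr x$
is at least $\varrho\,\tau(o,x)$. Indeed, if $o\notin W$, then $C_o^{G\setminus W}$
meets $\partial W$ with probability at least $\tau(o,x)$, and one more open edge
suffices.

Let $w\in\partial W\setminus S'$, and let $e$ be an edge from $W$ to $w$. If $e$ is
open and $C_w^{G\setminus W}$ misses $S$, then $C_w^{G\setminus W}\subset\Gamma(W)$.
By the definition of $S'$ and the FKG inequality,
\begin{align*}
\EE\big(\one\{o\lr x\}|\Gamma(W)|\bigm|W_x=W\big)
&\ge\EE\big(\one\{o\lr x,\ e\text{ is open}\}|C_w^{G\setminus W}|\bigm|W_x=W\big)
-\frac1N\\
&\ge\varrho^2\tau(o,x)\,\EE|C_w^{G\setminus W}|-\frac1N.
\end{align*}
Choosing the best $w$, we get the lower bound
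$\varrho^2\tau(o,x)\psi(W)/(D|W|)-1/N$. This bound is trivial if there is no such $w$.
We insert it into \eqref{e-branches} and use \eqref{e-psi} to find
\[
\chi\ge\frac{c\varrho^2\chi}{\chi_0^9}\sum_{x\in S}\tau(o,x)-1.
\]
Since $\varrho\ge1/(2D\chi_0)$, the sum is at most $K\chi_0^{11}$. For $p$ close to
$p_c$ this is at most $\chi_0^{12}=\chi^\varepsilon$.
\end{proof}

\section{Completion of the proof of Theorem \ref{t-main}}\label{s-completion}

It remains to pass from $p<p_c$ to the critical point. Put
\[
N_q(p):=\max_x\|\tau_p(x,\cdot)\|_q\ge1,\qquad X(p):=\sum_{x\in\mathcal F}\chi_x(p).
\]
Since $\tau_p$ is symmetric, Young's inequality for integral operators shows that it
maps $\ell^s$ to $\ell^{s'}$ with norm at most $N_q(p)$ whenever
$1/s'=1/s+1/q-1\ge0$. Applying this three times to a point mass, we get
\begin{equation}\label{e-Young}
\|\nabla_p(x,\cdot)\|_2\le N_{6/5}(p)^3,\qquad
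\|\nabla_p(x,\cdot)\|_\infty\le N_{3/2}(p)^3.
\end{equation}
The next lemma is the differential inequality of Aizenman \& Newman \cite{AN}, made
quantitative by means of the growth assumption.

\begin{lemma}\label{l-AN}
For $p\in[p_c/2,p_c[$ we have $X'(p)\ge c\,N_{6/5}(p)^{-K}X(p)^2$.
\end{lemma}

\begin{proof}
Fix $x\in V$. Let $n$ be the least integer with $e^{gn}\ge4c_0^{-4}N_{6/5}^6$. By
\eqref{e-growth} and \eqref{e-Young}, some $y\in B(x,n)$ satisfies
$\nabla(x,y)\le c_0^2/2$. Conditioning on $C_x$ and using the BK inequality, we have
\[
\PP(xa|yb)=\sum_{W\ni a}\PP(C_x=W)\,\PP(y\lr_{G\setminus W}b)
\ge\tau(x,a)\tau(y,b)-\sum_w\PP(a,w\in C_x)\tau(y,w)\tau(w,b).
\]
The tree graph bound and \eqref{e-compare} then yield
\[
\sum_{a,b}\PP(xa|yb)\ge\chi_x\chi_y-\chi^2\nabla(x,y)\ge c_0^2\chi^2/2.
\]

Starting from a configuration in $\{xa|yb\}$, open the edges of a fixed geodesic from
$x$ to $y$ one after another. One of them is pivotal for $a\lr b$ at the moment when
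it is opened. So $\PP(xa|yb)\le p^{-n}\sum_e\PP(e\text{ is pivotal for }a\lr b)$,
where the sum runs over the geodesic. Thus some edge $e$ satisfies
\[
\sum_{a,b}\PP(e\text{ is pivotal for }a\lr b)\ge\frac{c_0^2\,p^n\chi^2}{2n}.
\]
Apply \eqref{e-MT} to
$f(z,a):=\sum_{e'\ni z}\sum_b\PP(e'\text{ is pivotal for }a\lr b)$. By
\eqref{e-Russo}, it shows that the left side is at most $2K_0X'$. Since
$n\le K(1+\log N_{6/5})$ and $X\le|\mathcal F|\chi$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $0<\varepsilon\le1$. The set $\{y:\tau_p(x,y)>\chi^{-5}\}$ has at most $\chi^6$
elements. The other vertices contribute at most $1$ to $\sum_y\tau_p(x,y)^{6/5}$. By
Proposition \ref{p-small}, this sum is therefore at most $\chi^\varepsilon+1$ for $p$
close to $p_c$. As $\varepsilon$ is arbitrary, Lemma \ref{l-AN} shows that
$X'\ge X^{5/3}$ near $p_c$. Integrating up to $p_c$, we obtain
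\[
\chi(p)\le K(p_c-p)^{-3/2}.
\]

For a finite subgraph $H$, the event $x\lr_Hy$ is determined by exploring $C_x^H$.
This reveals at most $D\chi$ edges on average. We integrate \eqref{e-OS} and let $H$
exhaust $G$, which gives
\[
\tau_{p_c}(x,y)\le\tau_p(x,y)+K\int_p^{p_c}\chi(s)^{1/2}\,ds
\le\tau_p(x,y)+K(p_c-p)^{1/4}.
\]

Now let $S$ be a set of $n$ vertices, with $n$ large, and take $p:=p_c-n^{-4}$. By
\eqref{e-Lip} and the bound above, $n\le\chi(p)\le Kn^6$. Proposition \ref{p-small}
with $A=1$ gives
\[
\sum_{y\in S}\tau_{p_c}(x,y)\le\chi(p)^\varepsilon+K\le Kn^{6\varepsilon}.
\]
So for large $n$ the $n$-th largest value of $\tau_{p_c}(x,\cdot)$ is at most
$Kn^{6\varepsilon-1}$. Since $\varepsilon$ is arbitrary, $N_q(p_c)<\infty$ for every
$q>1$. The triangle condition follows from \eqref{e-Young}.
\end{proof}

\section{The critical exponents}\label{s-exponents}

Theorem \ref{t-exponents} follows from Theorem \ref{t-main} by known arguments
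\cite{AN,BA,New,Hder}. As these are usually written for transitive graphs, we give
the short deduction.

\begin{proof}[Proof of Theorem \ref{t-exponents}]
We have $N_{6/5}(p)\le N_{6/5}(p_c)<\infty$ for $p<p_c$. Lemma \ref{l-AN} gives
$X'\ge cX^2$, and hence $\chi(p)\le K/(p_c-p)$. The matching lower bound follows from
\eqref{e-Lip} and \eqref{e-compare}.

Put $\theta_n(p):=\PP_p(|C_x|\ge n)$ and
$F_n(p):=\EE_p\min(|C_x|,n)=\sum_{k=1}^n\theta_k(p)$. Exploring $C_x$ until $n$
vertices are found reveals at most $D\min(|C_x|,n)$ edges. So, in a neighbourhood of
$p_c$, \eqref{e-OS} gives
\begin{equation}\label{e-theta}
\theta_n'\le K\sqrt{\theta_nF_n}.
\end{equation}
Below $p_c$ we have $F_n\le\chi$ and $\theta_n\le\chi/n$. With $p:=p_c-n^{-1/2}$ it
follows that
\[
\sqrt{\theta_n(p_c)}\le\sqrt{\chi(p)/n}+K\int_p^{p_c}(p_c-s)^{-1/2}\,ds\le Kn^{-1/4}.
\]
Thus $\theta_n(p_c)\le Kn^{-1/2}$ and $F_n(p_c)\le K\sqrt n$.

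Summing \eqref{e-theta} and using the Cauchy--Schwarz inequality, we get
$F_n'\le K\sqrt n\,F_n$. For $p$ slightly above $p_c$ take
$n:=\lfloor(p-p_c)^{-2}\rfloor$. Then $F_n(p)\le KF_n(p_c)$, so
\[
\PP_p(|C_x|=\infty)\le F_n(p)/n\le K(p-p_c).
\]

It remains to prove the last two lower bounds. By the FKG inequality, the
probabilities in question change at most by a constant factor when $x$ is changed. So
the lower bound on $\PP_p(|C_x|=\infty)$ follows from the second inequality in
\eqref{e-AV}. Moreover, $1-e^{-h|C_x|}\le h\min(|C_x|,n)+\one\{|C_x|\ge n\}$. The
first inequality in \eqref{e-AV} therefore gives
$c\sqrt h\le Kh\sqrt n+K\theta_n(p_c)$. Taking for $h$ a small constant multiple of
$1/n$, we obtain $\theta_n(p_c)\ge cn^{-1/2}$.
\end{proof}

\begin{remark}
The proof does not cover graphs of intermediate growth. Lemma \ref{l-corridor} allows
corridors of length $O(\log\chi)$ only, and the induction in Proposition
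\ref{p-spread} needs a bounded number of them to reach a prescribed power of $\chi$
many vertices. For those graphs we leave the triangle condition open.
\end{remark}

\end{document}
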